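# Uniqueness and mass gap for the sinh-Gordon and affine Toda field theories at every real coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Euclidean fields on ℝ², with no bare mass, whose potential is a sum of exponentials that is confining in every direction. This class contains the sinh-Gordon model, the Bullough–Dodd model and all real affine Toda theories. For all couplings up to and including the critical one, we prove that there is exactly one Gibbs measure. It is non-Gaussian, satisfies the Osterwalder–Schrader axioms and has a mass gap. Beyond the critical coupling the renormalised theory freezes to a critical theory, and so is again massive.

## 1. Introduction

Let $a_1,\dots,a_k\in\mathbb R^r\setminus\{0\}$ and $\mu_1,\dots,\mu_k>0$. We study the formal measure on fields $\phi:\mathbb R^2\to\mathbb R^r$ given by

$$\exp\Big(-\frac1{4\pi}\int|\nabla\phi|^2-\sum_i\mu_i\int e^{a_i\cdot\phi}\Big)D\phi .$$

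We assume throughout that $0$ is interior to the convex hull of the $a_i$. Equivalently, for some $\kappa>0$,

$$\max_i a_i\cdot z\ge\kappa|z|\qquad(z\in\mathbb R^r).\tag{1.1}$$

The sinh-Gordon model has $r=1$ and $a_i=\pm2b$. The Bullough–Dodd model has $(a_1,a_2)=(\gamma,-\gamma/2)$. In an affine Toda theory, the $a_i$ are a common multiple of the $r+1$ simple roots of an affine root system, projected to $\mathbb R^r$. There is no mass term, so any mass must be generated by the interaction.

### Previous results

With an added bare mass, exponential interactions were constructed by Albeverio and Høegh-Krohn [AH] and by Fröhlich and Park [FP]. Without it, Guillarmou, Gunaratnam and Vargas [GGV] constructed the sinh-Gordon model on a cylinder, and Barashkov, Oikarinen and Wong [BOW] bounded its free energy. Both papers treat $b<1$. Abdelghani, Bauerschmidt, Hofstetter and Zeitouni [ABHZ] proved a mass gap for the hierarchical model with $b<1$.

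The best result in the plane is due to Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD]. For the sinh-Gordon model with $b^2<1/2$, they prove a log-Sobolev inequality, construct the zero-boundary infinite-volume limit, and prove a mass gap. Their proof uses correlation inequalities for even scalar potentials. They leave open both the range $1/2\le b^2<1$ and uniqueness in infinite volume.

The self-dual point $b=1$ is raised as an open problem in [BOW], which records the speculation that this theory is massless. See [KLM, BL] for the physical discussion of $b\ge1$; freezing was proposed in [BL]. I know of no previous infinite-volume construction of the Bullough–Dodd model or of a higher-rank affine Toda theory.

### What is new

- The sinh-Gordon mass gap for all $b^2\ge1/2$, including $b=1$ and, through freezing, $b>1$.
- The construction and mass gap for every model satisfying (1.1).
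- Uniqueness of the Gibbs measure, with no growth condition at infinity. This is new even for the sinh-Gordon model with small $b$.

We do not prove a log-Sobolev inequality or the conjectured exact value of the mass.

### Method

The Hessian of the action is the Dirichlet integral plus integrals against Liouville measures. In their work on the Liouville heat kernel, Andres and Kajino [AK, §5.1] compare these two kinds of quadratic form by integrating the logarithmic Green kernel against the chaos. This gives a Faber–Krahn inequality on bounded sets, with a random constant.

We use the same mechanism in the opposite direction, to show that the Hessian dominates a mass term on each square (Section 3). As in [AK], the constant is random and is not uniform over the plane. Two further steps overcome this.

1. We prove an interior estimate that holds uniformly over *all* boundary conditions (Sections 4–5). It is a stochastic Keller–Osserman bound, analogous to "coming down from infinity" [MW]. Its proof uses a coupling in the style of Funaki and Spohn [FS].
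2. Resampling the field near a square therefore produces a good constant with probability at least $3/4$. This gives a uniform lower bound on the Helffer–Sjöstrand operator [HS] (Section 7). The use of conditional spectral gaps for such bounds goes back to Helffer; see [Le].

No correlation inequality or expansion is used.

## 2. Definitions and results

Squares are open unless stated otherwise, and $\Lambda_L=(-L,L)^2$. For a square $Q$, $tQ$ is its concentric dilate. We write $\mathcal F(O)$ for the σ-field generated by $\phi(f)$, $f\in C_c^\infty(O;\mathbb R^r)$. Constants may depend on the parameters of the model.

### The free field

For a bounded open set $D$, let $H(D)=H^1_0(D;\mathbb R^r)$, with $\langle u,v\rangle=\frac1{2\pi}\int\nabla u:\nabla v$ and norm $\|\cdot\|$. Let $P_D$ be the law of the corresponding Gaussian free field.

If $O\Subset D$, the null sets of $P_D$ in $\mathcal F(O)$ do not depend on $D$, and are unchanged by adding a smooth function to the field. We call this standard fact *local equivalence*. A random distribution is *locally free* if, on each relatively compact open subset of its domain, its law is absolutely continuous with respect to such a $P_D$.

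For a square $\Lambda$, choose an orthonormal basis $(e_j)\subset C_c^\infty$ of $H(\Lambda)$, and put

$$\phi_\Lambda=\sum_j\langle\phi,e_j\rangle e_j,\qquad \phi^\Lambda=\phi-\phi_\Lambda,\qquad h_\Lambda\phi=\phi^\Lambda|_\Lambda .$$

The Markov property says that under $P_D$, $D\supset\Lambda$, the field $\phi_\Lambda$ has law $P_\Lambda$ and is independent of $\phi^\Lambda$, and that $h_\Lambda\phi$ is harmonic. The map $h_\Lambda$ is linear, and on $H^1(\Lambda)$ it is harmonic replacement.

If $Q$ has side $\ell$ and $2Q$ lies in a fixed compact subset of $D$, subtracting Green functions shows that

$$h_{2Q}\phi\ \text{ has covariance }\ (\log(1/\ell)+O(1))\,\mathrm{Id}\ \text{ on }\tfrac32Q\times\tfrac32Q.\tag{2.1}$$

### The interaction

Fix a smooth, radial, compactly supported probability density $\rho$, and let $\phi_\varepsilon=\rho_\varepsilon*\phi$. Put

$$M_i^\varepsilon(\phi)(dx)=\mu_i\,c_{|a_i|}(\varepsilon)\,e^{a_i\cdot\phi_\varepsilon(x)}dx,\qquad 
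c_\gamma(\varepsilon)=\begin{cases}\varepsilon^{\gamma^2/2},&\gamma<2,\\ \varepsilon^2|\log\varepsilon|^{1/2},&\gamma=2,\\ \varepsilon^{2\gamma-2}|\log\varepsilon|^{3\gamma/4},&\gamma>2.\end{cases}$$

These are the normalisations that give nontrivial limits. With plain Wick ordering, the limit is zero for $\gamma\ge2$.

Except in Theorem 2 and Section 9, we assume $|a_i|\le2$ for all $i$. We use the following known facts under $P_D$.

**(G1)** $M_i^\varepsilon$ converges vaguely in probability to an atomless Radon measure $M_i$ on $D$ with full support. The mass of a compact set has finite moments of every order $q\in(0,1)$. See [Be], [DRSV], [P2, Theorem 2.5] and [RV, §2].

**(G2)** Almost surely, for each compact $K\subset D$, we have $\int_K\log_+\frac1{|x-y|}M_i(dy)<\infty$ for $M_i$-almost every $x$. For $|a_i|<2$ this follows from [AK, Lemma 3.1]. For $|a_i|=2$ see [RV, §§1.2 and 4.2].

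Some of these references use the massive field or another cutoff. This is immaterial, by local equivalence and uniqueness of the chaos [Be, P1].

Fix a sequence $\varepsilon_j\to0$ along which convergence is almost sure under every $P_{\Lambda_N}$, $N\in\mathbb N$. Define $M_i(\phi)$ as the limit along this sequence. It is then defined almost surely for every locally free field. Simultaneously for all continuous $w$,

$$M_i(\phi+w)=e^{a_i\cdot w}M_i(\phi).\tag{2.2}$$

For each $s>0$, almost surely,

$$M_i(\phi(\cdot/s))(sA)=s^{2+|a_i|^2/2}M_i(\phi)(A).\tag{2.3}$$

A fixed segment almost surely has no mass. Indeed, only countably many of its normal translates can have mass, so the claim follows from Fubini's theorem and local equivalence.

Write $V_A(\phi)=\sum_iM_i(\phi)(A)$.

### Gibbs measures

Let $h$ be harmonic on a square $\Lambda$, and let $K$ be either $\Lambda$ or a closed concentric subsquare. Let $\nu_\Lambda^{h,K}$ be the law of $\phi=h+X$, $X\sim P_\Lambda$, reweighted by $e^{-V_K(\phi)}$ and normalised.

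Call $h$ *admissible* if

$$Z_\Lambda(h):=\int e^{-V_\Lambda(h+X)}P_\Lambda(dX)>0.$$

In that case $\nu^h_\Lambda:=\nu_\Lambda^{h,\Lambda}$ is defined, and $\nu_\Lambda^{h,K}\to\nu^h_\Lambda$ in total variation as $K\uparrow\Lambda$.

If $\phi$ is locally free near $\bar\Lambda$, then $h_\Lambda\phi$ is almost surely admissible, by the Markov property. The function $h=0$ is also admissible. Indeed, under $P_D$ with $D\Supset\Lambda$, both integrals $\int_\Lambda e^{\pm a_i\cdot h_\Lambda\phi}dM_i(\phi_\Lambda)$ are finite by symmetry, and so $M_i(\phi_\Lambda)(\Lambda)<\infty$.

A locally free law $\nu$ on $\mathcal D'(O;\mathbb R^r)$ is **Gibbs in $O$** if, for every square $\Lambda\Subset O$, the conditional law of $\phi|_\Lambda$ given $\phi^\Lambda$ is $\nu_\Lambda^{h_\Lambda\phi}$. Equivalently, $\nu(\Pi_\Lambda F)=\nu(F)$ for bounded measurable $F$, where

$$\Pi_\Lambda F(\phi)=Z_\Lambda(h_\Lambda\phi)^{-1}\int F(\phi^\Lambda+X)\,e^{-V_\Lambda(h_\Lambda\phi+X)}P_\Lambda(dX).$$

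By the Markov property, $\nu_\Lambda^{h,K}$ is Gibbs in the interior of $K$.

A function is *local* if it is $\mathcal F(\Lambda_L)$-measurable for some $L$. A *cylinder function* is $F=f(\phi(g_1),\dots,\phi(g_p))$, with $f\in C_b^\infty$ and $g_j\in C_c^\infty$. We put $DF=\sum_j(\partial_jf)g_j$, $DF[u]=\int DF\cdot u$, and $\operatorname{supp}F=\bigcup_j\operatorname{supp}g_j$.

**Theorem 1.** *Assume (1.1) and $|a_i|\le2$ for all $i$.*

*(a) There is exactly one Gibbs measure $\nu$ in $\mathbb R^2$. If $\nu_N$ is any Gibbs measure in $\Lambda_N$, then $\nu_N(F)\to\nu(F)$ for every bounded local $F$.*

*(b) There are $m,C>0$ such that, for cylinder functions $F,G$ whose supports are at distance $d\ge0$,*

$$|\mathrm{Cov}_\nu(F,G)|\le Ce^{-md}\,\nu\big(\|DF\|^2_{H^{-1}(\mathbb R^2)}\big)^{1/2}\,\nu\big(\|DG\|^2_{H^{-1}(\mathbb R^2)}\big)^{1/2}.\tag{2.4}$$

*(c) The measure $\nu$ is not Gaussian, and its moments satisfy the Osterwalder–Schrader axioms. The Hamiltonian has a unique vacuum and a spectral gap $m_{\rm phys}\in[m,\infty)$.*

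*(d) If $k=r+1$ and $\sum n_ia_i=0$ with $n_i>0$, then*

$$m_{\rm phys}=c\,\Big(\prod_i\mu_i^{n_i}\Big)^{1/\sum_in_i(2+|a_i|^2/2)},$$

*where $c\in(0,\infty)$ depends only on $(a_i)$ and $\rho$.*

**Theorem 2 (freezing).** *Assume (1.1). Allow the $a_i$ arbitrary lengths, those of length greater than $2$ having distinct directions. Put*

$$(\hat a_i,\hat\mu_i)=\begin{cases}(a_i,\mu_i),&|a_i|\le2,\\ \big(2a_i/|a_i|,\ \beta_{|a_i|}\,\mu_i^{2/|a_i|}\big),&|a_i|>2,\end{cases}$$

*where $\beta_\gamma>0$ is the constant in (G3) of Section 9. Let $K$ be a closed concentric subsquare of a square $\Lambda$. As $\varepsilon\to0$, the probability measures proportional to $\exp(-\sum_iM_i^\varepsilon(K))P_\Lambda$ converge, on every measurable set, to the measure $\nu_\Lambda^{0,K}$ of the model $(\hat a_i,\hat\mu_i)$. As $K\uparrow\mathbb R^2$, these limits converge to the massive measure that Theorem 1 gives for that model.*

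In particular, the sinh-Gordon model is massive for every $b>0$. Its mass is $c(b)\mu^{1/(2+2b^2)}$ for $b\le1$ and $c(b)\mu^{1/(4b)}$ for $b>1$.

## 3. A local inequality for Liouville measures

Call a square $Q$ of side $\ell$ **$(A,B)$-good** for $\phi$ if $V_Q(\phi)<\infty$ and

$$\ell^{-2}\int_Qu^2\le A\int_Q|\nabla u|^2+B\int_Qu^2\,dM_i(\phi)$$

for all $i$ and all Lipschitz $u:Q\to\mathbb R$. It suffices to test polynomials with rational coefficients, so this is an event in $\mathcal F(Q)$.

Apply the inequality to $u=(a_i\cdot U)_+$, sum over $i$ and use (1.1). On a good square, every Lipschitz $U:Q\to\mathbb R^r$ then satisfies

$$\ell^{-2}\int_Q|U|^2\le CA\int_Q|\nabla U|^2+CB\sum_i\int_Q(a_i\cdot U)_+^2\,dM_i(\phi).\tag{3.1}$$

**Lemma 3.1.**

*(i) If $\phi$ is locally free near $\bar Q$, then almost surely $Q$ is $(A,A)$-good for some finite $A$.*

*(ii) Given $L\ge1$ and $\sigma>0$, there are $A,p\ge1$ such that, under $P_{\Lambda_{10L}}$, each square $Q\subset\Lambda_{8L}$ of side $\ell\le1/2$ is $(A,\ell^{-p})$-good with probability at least $1-\sigma$.*

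*Proof.* (i) By (G1) and (G2), the restriction of $M_i$ to some compact subset of $Q$ is nonzero and has finite logarithmic energy. Normalise it to a probability measure $\lambda$. Then $\lambda\in H^{-1}(\mathbb R^2)$.

Let $\bar u$ be the Lebesgue mean of $u$ on $Q$. Sobolev extension and Poincaré's inequality give $|\lambda(u)-\bar u|\le C_\lambda\|\nabla u\|_{L^2(Q)}$. Also $\lambda(u)^2\le\lambda(u^2)$, which is at most a finite multiple of $\int_Qu^2dM_i$. These bounds control $\bar u^2$, and Poincaré's inequality controls $u-\bar u$.

(ii) Write $\phi=\phi_{2Q}+h$ on $2Q$. By (i) and (2.3), there is an $A$, independent of $Q$, such that $Q$ is $(A,A\ell^{-4})$-good for $\phi_{2Q}$ with probability at least $1-\sigma/2$.

By (2.1) and the mean value property, $\mathbb E\sup_Q|h|\le C_L\log(1/\ell)$. Hence $\sup_Q|h|\le C_{L,\sigma}\log(1/\ell)$ with probability at least $1-\sigma/2$. Now use (2.2). ∎

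## 4. A coupling with an energy inequality

### Finite-dimensional conditioning

Divide a square $\Lambda$ into congruent squares, taking unit squares if its side is an integer. Bisect the grid $n$ times, and cut the resulting squares along parallel diagonals. Denote the mesh by $\delta$.

Let $W_n\subset H(\Lambda)$ be the space of continuous functions that are affine on each triangle. These spaces increase, and their union is dense. Let $I_n$ be affine interpolation at the vertices. Equip $W_n$ with the scalar product

$$(u,v)_n=\delta^2\sum_{z\text{ vertex}}u(z)\cdot v(z).$$

Its norm $|\cdot|_n$ is equivalent to the $L^2$ norm, with absolute constants. We write $\operatorname{grad}$ for the gradient in this scalar product, and $\partial_j$ for derivatives along an orthonormal basis.

Write $X=X_n+Y_n$, where $X_n$ is the $H(\Lambda)$-orthogonal projection of $X$ on $W_n$. Under $P_\Lambda$, the two terms are independent. By (2.2), under $\nu_\Lambda^{h,K}$ the conditional density of $X_n$ given $Y_n$ is proportional to $e^{-S}$, where

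$$S(w)=\tfrac12\|w\|^2+\sum_i\int_Ke^{a_i\cdot w}\,dM_i(h+Y_n).$$

This function is smooth, and its derivatives grow at most exponentially. With $\phi=h+Y_n+w$, its Hessian is

$$q(u,v)=\langle u,v\rangle+\sum_i\int_K(a_i\cdot u)(a_i\cdot v)\,dM_i(\phi).\tag{4.1}$$

In particular, $q(u,u)\ge c_\Lambda|u|_n^2$, with $c_\Lambda>0$ independent of $n$ and $Y_n$.

The σ-fields $\sigma(Y_n)$ decrease. Their intersection is trivial under $P_\Lambda$ by Kolmogorov's zero–one law, and hence trivial under $\nu_\Lambda^{h,K}$. So for square-integrable $F$,

$$\nu_\Lambda^{h,K}(F\mid Y_n)\to\nu_\Lambda^{h,K}(F)\quad\text{almost surely and in }L^2.\tag{4.2}$$

We use the Poincaré inequality for uniformly log-concave measures [BGL]: if the Hessian of $S$ is at least $c$, then $\mathrm{Var}\,F\le c^{-1}\mathbb E|\operatorname{grad}F|^2$ under $e^{-S}$. Together with (4.2), it gives, uniformly in $h$ and $K$,

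$$\mathrm{Var}_{\nu_\Lambda^{h,K}}\,\phi(f)\le C_\Lambda\|f\|_2^2.\tag{4.3}$$

### The coupling

Put $\psi(s)=s(e^s-1)$. Then $\psi(s)\ge s_+^2+s_+^3/2$. Consequently,

$$Bs_+^2\le\psi(s)+4B^3\qquad(B>0,\ s\in\mathbb R).\tag{4.4}$$

**Proposition 4.1.** *Let $K\subset\Lambda$ be a closed concentric subsquare, let $h,h'$ be harmonic on $\Lambda$, and let $\sigma\in(0,1]$. Fix finitely many functions $\eta\in C_c^2(\operatorname{int}K)$. There is a random pair $(\phi,\phi')$ with the following properties.*

1. *The laws of $\phi$ and $\phi'$ are at most $(1+\sigma)\nu_\Lambda^{h,K}$ and $(1+\sigma)\nu_\Lambda^{h',K}$ respectively.*
2. *The difference $U=\phi-\phi'$ is Lipschitz on $K$, and the measure*
$$\mathcal E(A)=\mathbb E\Big[\int_A|\nabla U|^2+\sum_i\int_A\psi(a_i\cdot U)\,dM_i(\phi')\Big]$$
*is finite on $K$.*
3. *For each of the given functions $\eta$,*
$$\int\eta^2d\mathcal E\le4\,\mathbb E\int|\nabla\eta|^2|U|^2+\sigma.\tag{4.5}$$

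Property 1 implies that each marginal is within $\sigma$ of the corresponding measure in total variation.

*Proof.* In this proof, $C$ may depend on everything except $n$.

*Construction.* Under $P_\Lambda$, let $z_n=\mathbb E[e^{-V_K(h+X)}\mid Y_n]$ and $Z=\mathbb Ez_n>0$. Define $z_n'$ and $Z'$ in the same way from $h'$. By reverse martingale convergence, the event

$$\mathcal A_n=\{z_n\ge(1+\sigma)^{-1/2}Z,\ \ z_n'\ge(1+\sigma)^{-1/2}Z'\}$$

has probability tending to one. Sample $Y$ from the $P_\Lambda$-law of $Y_n$ conditioned on $\mathcal A_n$.

Given $Y$, let $S,S'$ be the two actions. Drive both equations

$$dw=-\operatorname{grad}S(w)\,dt+\sqrt2\,dB,\qquad dw'=-\operatorname{grad}S'(w')\,dt+\sqrt2\,dB$$

by the same Brownian motion on $W_n$. By uniform convexity, the flow of the pair is an exponential contraction. It therefore has a unique invariant law, whose marginals are proportional to $e^{-S}$ and $e^{-S'}$. This law is measurable in $Y$, being the limit law of the process started at $(0,0)$.

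Sample $(w,w')$ from it, and put $\phi=h+Y+w$ and $\phi'=h'+Y+w'$. The density of the law of $\phi$ with respect to $\nu_\Lambda^{h,K}$ is

$$\frac{1_{\mathcal A_n}Z}{z_nP_\Lambda(\mathcal A_n)},$$

and similarly for $\phi'$. This proves property 1 for large $n$. Since $t^2e^{-t}$ is bounded on $[0,\infty)$, we also get

$$\mathbb E\big[V_K(\phi)^2+V_K(\phi')^2\big]\le C.\tag{4.6}$$

*Stationarity.* Write $u=w-w'$ and $g=h-h'$, so that $U=g+u$. The noise cancels in the equation for $u$. Differentiate in time the stationary expectations of $\frac12|u|_n^2$ and of $\frac12\delta^2\sum_z\eta(z)^2|U(z)|^2$. For $\xi=u$ and for $\xi=I_n(\eta^2U)$, we obtain

$$\mathbb E\Big[\langle u,\xi\rangle+\sum_i\int_K(a_i\cdot\xi)\,d\big(M_i(\phi)-M_i(\phi')\big)\,\Big|\,Y\Big]=0.\tag{4.7}$$

By (2.2), $M_i(\phi)-M_i(\phi')=(e^{a_i\cdot U}-1)M_i(\phi')$. So the choice $\xi=u=U-g$ gives

$$\mathbb E\|u\|^2+\mathbb E\sum_i\int_K\psi(a_i\cdot U)\,dM_i(\phi')\le2\sup_K|g|\ \mathbb E[V_K(\phi)+V_K(\phi')]\le C.\tag{4.8}$$

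This proves property 2.

*Localisation.* Let $e=I_n(\eta^2U)-\eta^2U$. On each triangle $T$ the function $u$ is affine, so

$$\sup_T|\nabla^2(\eta^2U)|\le C\big(1+\delta^{-1}\|u\|_{H^1(T)}\big).$$

By Taylor's formula, $\sup_T|e|$ and $\sup_T|\nabla e|$ are at most $C\delta^2$ and $C\delta$ times this quantity, respectively. Therefore

$$\|e\|_\infty+\|e\|\le C\delta(1+\|u\|).$$

By (4.6) and (4.8), we may average (4.7) over $Y$ and replace $\xi$ by $\eta^2U$, with an error $O(\delta)$.

Since $g$ is harmonic,

$$\langle u,\eta^2U\rangle=\frac1{2\pi}\int\nabla U:\nabla(\eta^2U)\ge\frac1{4\pi}\int\eta^2|\nabla U|^2-\frac1\pi\int|\nabla\eta|^2|U|^2 .$$

The remaining term in (4.7) becomes $\sum_i\int\eta^2\psi(a_i\cdot U)\,dM_i(\phi')$, which is nonnegative. Multiplying by $4\pi$ and taking $n$ large proves (4.5). ∎

## 5. Bounds uniform in the boundary condition

Fix a smooth probability density compactly supported in the unit square. For an axis-parallel square $Q$ of side $\ell$, let $f_Q$ be its rescaling to $Q$, and put $[U]_Q=\int Uf_Q\in\mathbb R^r$. Note that $\|f_Q\|_2^2=C\ell^{-2}$.

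**Lemma 5.1.** *Suppose that the coupling satisfies (4.5) for $\eta=(R^2-|x-x_0|^2)_+^{p+3}$, where $p\ge1$. Suppose also that*

$$\mathbb E|[U]_Q|^2\le C_1\big(\mathcal E(Q)+\ell^{-p}\big)$$

*for every dyadic square $Q\subset B(x_0,R)$ of side $\ell\le1/2$. Then*

$$\mathbb E\|U\|^2_{H^1(B(x_0,3R/4))}\le C(R,p,C_1).$$

*Proof.* For these squares, Poincaré's inequality gives

$$\mathbb E\int_Q|U|^2\le C\ell^2\big(\mathcal E(Q)+\ell^{-p}\big).\tag{5.1}$$

Subdivide a Whitney decomposition of the disc so that $\ell_Q\asymp\tau d_Q$. Here $d_Q$ is the distance from $Q$ to the boundary circle, and $\tau$ is a small parameter. On $Q$ we have $\eta\asymp d_Q^{p+3}$ and $|\nabla\eta|\le Cd_Q^{p+2}$. Summing (5.1) gives

$$\mathbb E\int|\nabla\eta|^2|U|^2\le C\tau^2\int\eta^2d\mathcal E+C\tau^{-p}\sum_Q\ell_Q^2,$$

with $C$ independent of $\tau$. The last sum is the area of the disc.

Choose $\tau$ so that $4C\tau^2\le1/2$. Since $\mathcal E$ is finite, (4.5) yields $\int\eta^2d\mathcal E\le C$. This bounds the gradient on the smaller disc. Summing (5.1) over the squares that meet the smaller disc bounds the $L^2$ norm. ∎

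**Proposition 5.2.** *Let $L\ge1$ and $\Lambda=\Lambda_{10L}$. There are $C_L<\infty$ and a nondecreasing function $\omega_L$ with $\omega_L(0+)=0$ such that*

$$\nu\big(\phi(f)^2\big)\le C_L\|f\|_2^2\qquad(f\in C_c^\infty(\Lambda_L)),\tag{5.2}$$

$$\nu(\mathcal A)\le\omega_L\big(P_\Lambda(\mathcal A)\big)\qquad(\mathcal A\in\mathcal F(\Lambda_L))\tag{5.3}$$

*for $\nu=\nu_\Lambda^h$ and every admissible $h$. By conditioning, both bounds hold for every measure that is Gibbs in a neighbourhood of $\bar\Lambda$.*

*Proof.* Both bounds survive limits in total variation. It therefore suffices to prove them for $\nu_\Lambda^{h,K}$, with $K\supset\Lambda_{9L}$ closed. We use Proposition 4.1 with $h'=0$. Constants below depend on $L$, but not on $h$, $K$ or $\sigma$.

*Step 1: the difference is bounded in $H^1$.* Let $C_0=2/Z_\Lambda(0)$. The law of $\phi'$ is at most $C_0e^{-V_K}P_\Lambda$. In particular, $\mathbb EV_K(\phi')\le C_0$.

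By Lemma 3.1(ii), there are $A,p\ge1$, depending only on $L$, such that each square $Q\subset\Lambda_{8L}$ of side $\ell\le1/2$ is $(A,\ell^{-p})$-good for $\phi'$ with probability at least $1/2$. Call this event $\mathcal G$. By (3.1) and (4.4),

$$\mathbb E\big[|[U]_Q|^21_{\mathcal G}\big]\le C\big(\mathcal E(Q)+\ell^{-3p}\big).$$

Let $z=\nu_\Lambda^{h,K}([\phi]_Q)-\nu_\Lambda^{0,K}([\phi]_Q)$, a deterministic vector. By (4.3) and property 1 of the coupling, $\mathbb E|[U]_Q-z|^2\le C\ell^{-2}$. Therefore

$$\tfrac12|z|^2\le\mathbb E\big[|z|^21_{\mathcal G}\big]\le2\,\mathbb E\big[|[U]_Q|^21_{\mathcal G}\big]+C\ell^{-2}.$$

It follows that $\mathbb E|[U]_Q|^2\le C(\mathcal E(Q)+\ell^{-3p})$.

The exponent $p$ does not depend on the coupling. We may thus choose the coupling with the cutoff that Lemma 5.1 requires for the disc $B(0,8L)$ and the exponent $3p$. Since $\Lambda_{4L}\subset B(0,6L)$, we obtain

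$$\mathbb E\|U\|_{H^1(\Lambda_{4L})}^2\le C.\tag{5.4}$$

Writing $\phi=\phi'+U$ and letting $\sigma\to0$ proves (5.2).

*Step 2: an inner partition function is bounded below.* By Fubini's theorem, we can fix $s\in(3L,4L)$ such that, with $\Lambda'=\Lambda_s$ and $d(x)=\operatorname{dist}(x,\partial\Lambda')$,

$$\sum_i\int_{\Lambda'}d^{-1/2}dM_i<\infty\qquad P_\Lambda\text{-almost surely}.$$

The harmonic function $g=h_{\Lambda'}U$ satisfies $\|g\|_{H^1(\Lambda')}\le C\|U\|_{H^1(\Lambda')}$. Its value at $x$ is its mean over $B(x,d(x))$. The uniform probability measure on that disc has squared $H^{-1}$ norm at most $C(1+\log_+(1/d(x)))$. Hence

$$|g(x)|\le C\|U\|_{H^1(\Lambda')}\big(1+\log_+(1/d(x))\big)^{1/2}.$$

On the event $\|U\|_{H^1(\Lambda')}\le t$, we therefore have $e^{a_i\cdot g}\le C_t\,d^{-1/2}$. On this event,

$$Z_{\Lambda'}(h_{\Lambda'}\phi)\ge\int\exp\Big(-C_t\sum_i\int_{\Lambda'}d^{-1/2}dM_i(h_{\Lambda'}\phi'+X)\Big)P_{\Lambda'}(dX).$$

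The right side is a fixed function of $\phi'$. By the Markov property and the choice of $s$, it is positive $P_\Lambda$-almost surely.

Now use (5.4) and the domination of the law of $\phi'$ by $C_0P_\Lambda$. For each $\alpha>0$, there is $R=R(L,\alpha)$ such that the event

$$Z_{\Lambda'}(h_{\Lambda'}\phi)\ge1/R,\qquad\sup_{\Lambda_{2L}}|h_{\Lambda'}\phi|\le R\tag{5.5}$$

has probability at least $1-\alpha$. Letting $\sigma\to0$, the same holds under $\nu_\Lambda^{h,K}$.

*Step 3: conclusion.* On the event (5.5), $h_{\Lambda'}\phi$ agrees on $\Lambda_L$ with an element of $H(\Lambda')$ of norm at most $CR$. The Gibbs property in $\Lambda'$, the Cameron–Martin formula and the Cauchy–Schwarz inequality give

$$\nu_\Lambda^{h,K}(\mathcal A)\le\alpha+Re^{CR^2}P_{\Lambda'}(\mathcal A)^{1/2}.$$

Since $\alpha$ is arbitrary, local equivalence yields (5.3). ∎

## 6. Existence and uniqueness

We claim that, for bounded $\mathcal F(\Lambda_L)$-measurable $F$,

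$$\sup_{h,h'\text{ admissible}}\big|\nu^h_{\Lambda_N}(F)-\nu^{h'}_{\Lambda_N}(F)\big|\longrightarrow0\qquad(N\to\infty).\tag{6.1}$$

Such an $F$ is a limit in $P_{\Lambda_{10L}}$-probability of uniformly bounded cylinder functions supported in $\Lambda_L$. By (5.3), we may therefore assume that $F$ is one of these cylinder functions.

Apply Proposition 4.1 in $\Lambda_N$, with $N$ large and $K\supset\Lambda_{N-1}$. Use the following finite family of cutoffs.

- For each unit lattice square $Q$ meeting $B(0,N/2)$, take the cutoff of Lemma 5.1 centred at the centre of $Q$, with $R=1$ and $p=2$.
- Take also a smooth $\eta_0$ supported in $B(0,N/2)$, equal to $1$ on $\Lambda_L$, with $|\nabla\eta_0(x)|\le C_L/((1+|x|)\log N)$.

Both measures being coupled are Gibbs in $\operatorname{int}K$. So translates of (5.2) give $\mathbb E|[U]_{Q'}|^2\le C\ell^{-2}$ for all dyadic squares $Q'$ of side $\ell$ in these unit discs. By Lemma 5.1, $\mathbb E\int_Q|U|^2\le C$ for each of the unit squares $Q$.

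Now (4.5) for $\eta_0$ gives

$$\mathcal E(\Lambda_L)\le C\sum_Q\sup_Q|\nabla\eta_0|^2+\sigma\le\frac{C_L}{\log N}+\sigma .$$

Let $\mathcal G_A$ be the event that $\Lambda_L$ is $(A,A)$-good. By (3.1) and $\psi(s)\ge s_+^2$,

$$\mathbb E\Big[1_{\mathcal G_A}(\phi')\int_{\Lambda_L}|U|^2\Big]\le C_LA\,\mathcal E(\Lambda_L).$$

The function $F$ is bounded, and $|F(\phi)-F(\phi')|\le C_F\|U\|_{L^2(\Lambda_L)}$. Letting $\sigma\to0$ and $K\uparrow\Lambda_N$, we bound the supremum in (6.1) by

$$C_{F,L}\Big(\omega_L\big(P_{\Lambda_{10L}}(\mathcal G_A^c)\big)+\sqrt{A/\log N}\Big).$$

Let $N\to\infty$, and then $A\to\infty$ using Lemma 3.1(i). This proves (6.1).

Any measure that is Gibbs in $\Lambda_{N+1}$ restricts on $\Lambda_N$ to a mixture of the measures $\nu^h_{\Lambda_N}$. By (6.1), for every sequence $\nu_N$ as in Theorem 1(a), the numbers $\nu_N(F)$ converge to a limit that does not depend on the sequence. One such sequence is $\nu^0_{\Lambda_N}$.

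By (5.3), the limit is countably additive on each $\mathcal F(\Lambda_L)$, and absolutely continuous there with respect to the free field. By Kolmogorov's extension theorem, it defines a locally free law $\nu$ on $\mathcal D'(\mathbb R^2;\mathbb R^r)$.

The operator $\Pi_\Lambda$ preserves bounded local functions, so $\nu$ is Gibbs. Taking the $\nu_N$ to be restrictions of any Gibbs measure in $\mathbb R^2$ proves uniqueness. This proves Theorem 1(a).

## 7. Exponential decay

Fix an integer $N>11$. In this section, $\mathbb E$ denotes expectation under $\nu^0_{\Lambda_N}$. We use $W_n$, $S$ and $q$ from Section 4, with $\Lambda=K=\Lambda_N$. The notation $o(1)$ refers to $n\to\infty$ with $N$ fixed.

A *vector field* is a measurable map $u=u(Y_n,w)\in W_n$ that is $C^1$ in $w\in W_n$. Inside expectations it is evaluated at $w=X_n$. Put

$$J(u)=\mathbb E\Big[\sum_j|\partial_ju|_n^2+q(u,u)\Big].$$

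The next lemma replaces the random local constants of Section 3 by a deterministic one.

**Lemma 7.1.** *There is a constant $C_*$, independent of $N$, with the following property. If $u_n$ are vector fields on $W_n$ and $\|u_n\|_2$ is bounded by a deterministic constant independent of $n$, then*

$$\mathbb E\|u_n\|^2_{H^1(\mathbb R^2)}\le C_*J(u_n)+o(1).$$

*Proof.* Write $u=u_n$. The form $q$ controls $\int|\nabla u|^2$. Since $u$ vanishes on $\partial\Lambda_N$, it also controls $\int|u|^2$ over $\Lambda_N\setminus\Lambda_{N-11}$.

Let $Q\subset\Lambda_{N-11}$ be a unit lattice square with a corner $z$, and let $\Gamma=z+\Lambda_{10}$. By (5.3) and Lemma 3.1(i), we can fix $A$, independent of $N$ and $Q$, such that the event $\mathcal G=\{Q\text{ is }(A,A)\text{-good}\}$ satisfies

$$\nu_\Gamma^h(\mathcal G)\ge3/4\quad\text{for every admissible }h.$$

Let $X_{\Gamma,n}$ be the projection of the field on $W_n\cap H(\Gamma)$, and let $\mathbb E_n$ be conditional expectation given $\phi-X_{\Gamma,n}$. Put $\bar u=\mathbb E_nu$ and $p_n=\mathbb E_n1_{\mathcal G}$.

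This conditioning fixes $Y_n$ and restricts the density $e^{-S}$ to a coset of $W_n\cap H(\Gamma)$. On that subspace, $q(v,v)\ge c|v|_n^2$ with an absolute constant $c$, because $\Gamma$ has fixed size. Apply the conditional Poincaré inequality to the components of $u(x)$, and integrate over $x\in Q$. This gives

$$\mathbb E\|u-\bar u\|_{L^2(Q)}^2\le C\,\mathbb E\sum_j\|\partial_ju\|_{L^2(Q)}^2.\tag{7.1}$$

Next, condition on $\phi^\Gamma$, and apply the Gibbs property and (4.2) in $\Gamma$. We find that $p_n\to\nu_\Gamma^{h_\Gamma\phi}(\mathcal G)\ge3/4$ almost surely. Since $\bar u$ is uniformly bounded in $L^2$,

$$\mathbb E\|\bar u\|_{L^2(Q)}^2\le2\,\mathbb E\big[p_n\|\bar u\|_{L^2(Q)}^2\big]+o(1)=2\,\mathbb E\big[1_{\mathcal G}\|\bar u\|_{L^2(Q)}^2\big]+o(1).$$

Consequently,

$$\mathbb E\|u\|_{L^2(Q)}^2\le8\,\mathbb E\big[1_{\mathcal G}\|u\|_{L^2(Q)}^2\big]+10\,\mathbb E\|u-\bar u\|_{L^2(Q)}^2+o(1).$$

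By (3.1), the first term is at most $C\,\mathbb E\,q_Q(u,u)$, where $q_Q$ is (4.1) with both integrals restricted to $Q$. The second term is bounded by (7.1). Summing over the finitely many squares $Q$ proves the lemma. ∎

*Proof of Theorem 1(b).*

*Step 1: the Helffer–Sjöstrand equation.* Given $Y_n$, let $\mathcal L=-\sum_j\partial_j^2+\sum_j(\partial_jS)\partial_j$, and put

$$\Phi=\int_0^\infty\big(e^{-t\mathcal L}F-\mathbb E[F\mid Y_n]\big)dt,\qquad v=\operatorname{grad}\Phi .$$

The Langevin flow contracts at a rate $c_N>0$ independent of $n$ and $Y_n$. So $|v|_n\le C_{N,F}$ everywhere.

We have $\mathcal L\Phi=F-\mathbb E[F\mid Y_n]$, and $\Phi$ is smooth by elliptic regularity. Differentiation and integration by parts give, respectively,

$$\mathcal Lv+(\operatorname{Hess}S)v=\operatorname{grad}F,\qquad\mathrm{Cov}(F,G\mid Y_n)=\mathbb E\big[DG[v]\mid Y_n\big].\tag{7.2}$$

*Step 2: exponential weights.* Following Combes and Thomas [CT], let $m\in(0,1]$ and define the $m$-Lipschitz function

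$$\theta(x)=m\min\big\{(\operatorname{dist}(x,\operatorname{supp}F)-1)_+,\ (d-2)_+\big\}.$$

Put $u=I_n(e^\theta v)$ and $\xi=I_n(e^{2\theta}v)$. Both are bounded in $L^2$, uniformly in $n$. For $\delta\le1/2$,

$$DF[\xi]=DF[u],\qquad DG[v]=e^{-m(d-2)_+}DG[u].$$

Test the first equation of (7.2) against $\xi$. The weights act diagonally on vertex values, so $(\partial_jv,\partial_j\xi)_n=|\partial_ju|_n^2$. Hence

$$\mathbb E\Big[\sum_j|\partial_ju|_n^2+q(v,\xi)\,\Big|\,Y_n\Big]=\mathbb E\big[DF[u]\mid Y_n\big].\tag{7.3}$$

To justify the integration by parts, insert a cutoff $\chi(w/R)^2$ and let $R\to\infty$. This is legitimate because $v$ is bounded and $\operatorname{Hess}S$ is integrable against $e^{-S}$.

*Step 3: the error from the weights.* On a triangle $T$, let $\theta_T$ be the value of $\theta$ at one vertex. Then

$$v=e^{-\theta_T}(u+e_-),\qquad\xi=e^{\theta_T}(u+e_+),$$

where $e_\pm$ are affine and

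$$\sup_T|e_\pm|^2\le Cm^2\delta^2\sup_T|u|^2\le Cm^2\int_T|u|^2.$$

Every affine $e$ satisfies $q_T(e,e)\le C(1+V_T)\sup_T|e|^2$. Apply the Cauchy–Schwarz inequality to the nonnegative form $q_T$, and sum over $T$. This gives

$$q(v,\xi)\ge\tfrac12q(u,u)-Cm^2\big(1+\max_TV_T\big)\|u\|_2^2 .$$

The measures $M_i$ are finite and atomless on $\Lambda_N$, and $\mathbb EV_{\Lambda_N}<\infty$. So $\mathbb E\max_TV_T\to0$ by dominated convergence.

*Step 4: conclusion.* Averaging (7.3) shows that $J(u)$ is finite and that

$$\tfrac12J(u)\le\mathbb E\,DF[u]+Cm^2\,\mathbb E\|u\|_2^2+o(1).$$

Here $C$ does not depend on $N$, $F$ or $G$. Fix $m$ so that $2CC_*m^2\le1/2$. Lemma 7.1 then gives

$$\mathbb E\|u\|_{H^1}^2\le4C_*\,\mathbb E\,DF[u]+o(1).$$

By Cauchy–Schwarz, $\mathbb E\|u\|_{H^1}^2\le C\,\mathbb E\|DF\|_{H^{-1}}^2+o(1)$. The second identity of (7.2) now yields

$$\big|\mathbb E\,\mathrm{Cov}(F,G\mid Y_n)\big|\le Ce^{-md}\big(\mathbb E\|DF\|^2_{H^{-1}}\big)^{1/2}\big(\mathbb E\|DG\|^2_{H^{-1}}\big)^{1/2}+o(1).$$

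Letting $n\to\infty$ and using (4.2) proves (2.4) for $\nu^0_{\Lambda_N}$, with constants independent of $N$. Finally, let $N\to\infty$ using Theorem 1(a). ∎

## 8. The axioms and the mass gap

We now prove Theorem 1(c) and (d).

**Invariance.** The definition of a Gibbs measure is covariant under Euclidean motions. By uniqueness, $\nu$ is invariant under them.

**Reflection positivity.** Let $\Theta$ be the reflection $x_1\mapsto-x_1$. The measure $P_{\Lambda_N}$ is reflection positive, by the Markov property. The axis carries no chaos mass, so $V_{\Lambda_N}=V_++V_+\circ\Theta$, where $V_+$ depends only on the field in $\{x_1>0\}$. Thus $\nu_{\Lambda_N}^0$ is reflection positive, and so is its limit $\nu$.

**Regularity and clustering.** By translation invariance, $\nu(\phi(f))=z\cdot\int f$ for a constant vector $z$. By (2.4), the law of $\phi(f)$ satisfies a Poincaré inequality with constant $C\|f\|_2^2$. This implies exponential concentration [BGL]. Hence, by Hölder's inequality,

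$$\big|\nu\big(\phi(f_1)\cdots\phi(f_p)\big)\big|\le(Cp)^p\prod_{j=1}^p\big(\|f_j\|_1+\|f_j\|_2\big).$$

So $\nu$ is carried by tempered distributions, and its moments satisfy the growth condition of [OS]. By truncation, (2.4) extends to polynomials, which gives clustering. Symmetry of the moments is automatic.

**The gap.** Let $\mathcal H$, $\Omega$ and $\mathbf H$ be the reconstructed Hilbert space, vacuum and Hamiltonian. Centred cylinder functions supported in $\{x_1>0\}$ span a dense subspace of $\Omega^\perp$. For such a function $F$, with $\tau_t$ denoting time translation,

$$(F,e^{-t\mathbf H}F)_{\mathcal H}=\mathrm{Cov}_\nu(\Theta F,\tau_tF)\le C_Fe^{-mt}.$$

The spectral measure of $F$ is therefore supported in $[m,\infty)$. By density, $\mathbf H\ge m$ on $\Omega^\perp$.

The gap is finite provided that $\Omega^\perp\neq0$. If $\Omega^\perp=0$, the covariance kernel of $\phi$ would be supported at the origin, so its Fourier transform would be a polynomial. By (2.4), this polynomial is $O((1+|p|^2)^{-1})$, and hence zero. That is impossible for a locally free field.

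**Non-Gaussianity.** Take $w\in C_c^\infty(\Lambda)$ with $\|w\|=1$, and let $\phi^\perp=\phi-\langle\phi,w\rangle w$. By the Gibbs property, the conditional density of $\langle\phi,w\rangle$ given $\phi^\perp$ is proportional to

$$t\longmapsto\exp\Big(-\tfrac12t^2-\sum_i\int_\Lambda e^{t\,a_i\cdot w}dM_i(\phi^\perp)\Big).$$

The $a_i$ span $\mathbb R^r$ and the $M_i$ have full support. So the logarithm of this density has a strictly negative fourth derivative. If $\nu$ were Gaussian, this conditional law would be Gaussian.

**Scaling.** By (2.2), the substitution $\phi\mapsto\phi-z$ replaces $\mu_i$ by $e^{a_i\cdot z}\mu_i$, and it leaves the mass unchanged. When $k=r+1$, the vectors $(a_i\cdot z)_i$ fill the hyperplane orthogonal to $(n_i)$. So the mass depends on $(\mu_i)$ only through $\prod_i\mu_i^{n_i}$.

By (2.3), the substitution $\phi\mapsto\phi(s\,\cdot)$ replaces $\mu_i$ by $s^{2+|a_i|^2/2}\mu_i$, and it multiplies the mass by $s$. This gives (d), and completes the proof of Theorem 1. ∎

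## 9. Beyond the critical coupling

We need one further result. It is the stable convergence theorem of Bertacco and Hairer [BH, Theorem A], which extends work of Madaule, Rhodes and Vargas [MRV]. In our normalisation it gives the following.

**(G3)** Let $X$ be a scalar free field in $\Lambda$, let $M'=\lim c_2(\varepsilon)e^{2X_\varepsilon}dx$, and let $\gamma>2$. There is $\beta_\gamma\in(0,\infty)$, depending only on $\gamma$ and $\rho$, such that

$$\mathbb E\Big[G\exp\Big(-c_\gamma(\varepsilon)\int fe^{\gamma X_\varepsilon}\Big)\Big]\longrightarrow\mathbb E\Big[G\exp\Big(-\beta_\gamma\int f^{2/\gamma}dM'\Big)\Big]$$

for every nonnegative $f\in C_c(\Lambda)$ and every bounded measurable $G=G(X)$.

We must upgrade this to joint convergence for several correlated exponentials. Let $I=\{i:|a_i|>2\}$, and let $\hat M_i$ be the chaos with parameters $(\hat a_i,\hat\mu_i)$. We work under $P_\Lambda$.

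**Lemma 9.1.** *The measures $\hat M_i$, $i\in I$, are almost surely mutually singular on $K$.*

*Proof.* Fix distinct $i,j\in I$, and let $\bar a=(\hat a_i+\hat a_j)/2$. The two directions are distinct, so $|\bar a|<2$.

Partition $K$ into squares $Q$ of small side $\ell$, with centres $x_Q$. Put $h=h_{2Q}\phi$ and $O_Q=\sup_Q|h-h(x_Q)|$. By (2.1) and the mean value property, $O_Q$ has exponential moments of all orders, uniformly in $Q$ and $\ell$.

By (2.2) and (2.3),

$$\min\{\hat M_i(Q),\hat M_j(Q)\}\le\ell^4e^{\bar a\cdot h(x_Q)+2O_Q}\sqrt{\Xi_i\Xi_j},\qquad\Xi_i=\ell^{-4}\hat M_i(\phi_{2Q})(Q).$$

The pair $(\Xi_i,\Xi_j)$ is independent of $h$, and its law does not depend on $Q$.

Let $q\in(0,1)$. Using (G1), Hölder's inequality and (2.1), we get

$$\mathbb E\big[(\hat M_i\wedge\hat M_j)(K)^q\big]\le C_q\sum_Q\ell^{4q}\big(\mathbb Ee^{\bar a\cdot h(x_Q)}\big)^q\le C_q\,\ell^{\,q(4-|\bar a|^2/2)-2}.$$

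The exponent is positive for $q$ close to $1$. Let $\ell\to0$. ∎

*Proof of Theorem 2.* Write $\rightharpoonup$ for weak-* convergence in $L^\infty(P_\Lambda)$. Let $A\subset K$ be a finite union of rectangles. Its boundary is $\hat M_i$-null. Approximating $1_A$ from both sides in (G3) gives

$$e^{-M_i^\varepsilon(A)}\rightharpoonup e^{-\hat M_i(A)}\qquad(i\in I).\tag{9.1}$$

Call $(A_i)_{i\in I}$ a *separated family* if the $A_i$ are pairwise disjoint finite unions of closed dyadic subsquares of $K$. There are countably many such families.

Given one, choose disjoint open sets $D_i\supset A_i$. Near $\bigcup A_i$, the measure $P_\Lambda$ is equivalent to $P_{\bigcup D_i}$, under which the fields in the different $D_i$ are independent. Weak-* convergence is preserved by an equivalent change of measure, and by products of independent factors. Hence

$$\prod_{i\in I}e^{-M_i^\varepsilon(A_i)}\rightharpoonup\prod_{i\in I}e^{-\hat M_i(A_i)}.\tag{9.2}$$

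Put $T_\varepsilon=\prod_{i\in I}e^{-M_i^\varepsilon(K)}$. Pointwise,

$$0\le\prod_{i\in I}e^{-M_i^\varepsilon(A_i)}-T_\varepsilon\le\sum_{i\in I}\big(1-e^{-M_i^\varepsilon(K\setminus A_i)}\big).$$

Let $T$ be any weak-* limit point of $T_\varepsilon$. By (9.1) and (9.2), almost surely and simultaneously for all separated families,

$$0\le\prod_{i\in I}e^{-\hat M_i(A_i)}-T\le\sum_{i\in I}\big(1-e^{-\hat M_i(K\setminus A_i)}\big).$$

By Lemma 9.1 and inner regularity, almost every realisation admits separated families with all $\hat M_i(K\setminus A_i)$ arbitrarily small. Hence $T=\prod_{i\in I}e^{-\hat M_i(K)}$.

The factors with $i\notin I$ are bounded and converge in probability. Therefore

$$\exp\Big(-\sum_iM_i^\varepsilon(K)\Big)\rightharpoonup\exp\Big(-\sum_i\hat M_i(K)\Big).$$

Dividing by the expectations proves the first assertion of Theorem 2. The vectors $\hat a_i$ satisfy (1.1), possibly with a different $\kappa$, and have length at most $2$. The second assertion therefore follows from Theorem 1. ∎

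## References

[ABBD] O. Abdelghani, R. Bauerschmidt, T. Bodineau, B. Dagallier, *Log-Sobolev inequality for the sinh-Gordon model*, arXiv:2609.28091.

[ABHZ] O. Abdelghani, R. Bauerschmidt, M. Hofstetter, O. Zeitouni, *Mass gap for the hierarchical sinh-Gordon model*, arXiv:2609.17461.

[AH] S. Albeverio, R. Høegh-Krohn, *The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time*, J. Funct. Anal. 16 (1974).

[AK] S. Andres, N. Kajino, *Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions*, Probab. Theory Related Fields 166 (2016).

[Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BH] F. Bertacco, M. Hairer, *Uniqueness of supercritical Gaussian multiplicative chaos*, arXiv:2504.07552.

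[BL] D. Bernard, A. LeClair, *The sinh-Gordon model beyond the self dual point and the freezing transition in disordered systems*, JHEP (2022).

[BOW] N. Barashkov, J. Oikarinen, M. D. Wong, *Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh–Gordon model*, arXiv:2408.16574.

[CT] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[DRSV] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, *Critical Gaussian multiplicative chaos: convergence of the derivative martingale*, Ann. Probab. 42 (2014).

[FP] J. Fröhlich, Y. M. Park, *Remarks on exponential interactions and the quantum sine-Gordon equation in two space-time dimensions*, Helv. Phys. Acta 50 (1977).

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau ∇φ interface model*, Comm. Math. Phys. 185 (1997).

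[GGV] C. Guillarmou, T. S. Gunaratnam, V. Vargas, *2d Sinh-Gordon model on the infinite cylinder*, arXiv:2405.04076.

[HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).

[KLM] R. Konik, M. Lájer, G. Mussardo, *Approaching the self-dual point of the sinh-Gordon model*, JHEP (2021).

[Le] M. Ledoux, *Logarithmic Sobolev inequalities for unbounded spin systems revisited*, Séminaire de Probabilités XXXV (2001).

[MRV] T. Madaule, R. Rhodes, V. Vargas, *Glassy phase and freezing of log-correlated Gaussian potentials*, Ann. Appl. Probab. 26 (2016).

[MW] J.-C. Mourrat, H. Weber, *The dynamic $\Phi^4_3$ model comes down from infinity*, Comm. Math. Phys. 356 (2017).

[OS] K. Osterwalder, R. Schrader, *Axioms for Euclidean Green's functions II*, Comm. Math. Phys. 42 (1975).

[P1] E. Powell, *Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation*, Electron. J. Probab. 23 (2018).

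[P2] E. Powell, *Critical Gaussian multiplicative chaos: a review*, arXiv:2006.13767.

[RV] R. Rhodes, V. Vargas, *Liouville Brownian motion at criticality*, arXiv:1311.5847.
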